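\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\OO{{\mathrm O}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Almost Ricci-flat manifolds]{Schwarzschild metrics and fundamental groups of almost Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the members of a family of groups are fundamental groups of closed almost Ricci-flat manifolds of one and the same dimension if and only if they contain nilpotent subgroups of bounded index and bounded length. Thus the Margulis lemma of Kapovitch and Wilking has a converse, even when the Ricci curvature is required to be small from both sides.
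\end{abstract}

\maketitle

\section{Introduction}

All manifolds and metrics below are smooth, and $S^1=\R/2\pi\Z$. If $g$ is a Riemannian metric on a closed connected manifold, then $\diam(g)$ is its diameter and $\|\Ric(g)\|$ is the maximum of the pointwise norm of its Ricci tensor. We say that a group is \emph{nilpotent of length at most $\ell$} if it has a central series with at most $\ell$ factors, all of them cyclic. This property passes to subgroups and quotients.

We study the Ricci counterpart of Gromov's almost flat manifolds \cite{Gromov}.

\begin{defn}[see {\cite[Sect. 1]{Lott}}]
A closed connected manifold is \emph{almost Ricci-flat} if it carries a sequence of metrics $g_j$ such that $\diam(g_j)$ is bounded and $\|\Ric(g_j)\|\to 0$.
\end{defn}

V. Kapovitch and B. Wilking \cite{KW} proved that there are constants $\varepsilon(n)>0$ and $C(n)$ with the following property. If a closed $n$-manifold has a metric with $\Ric\cdot\diam^2\ge-\varepsilon(n)$, then its fundamental group contains a subgroup of index at most $C(n)$ that is nilpotent of length at most $n$. In their final remarks they discuss how much more can be said. They quote a partial converse, due to Wilking, in which relations may be imposed far away from the small ball under consideration, and they ask whether the torsion of the nilpotent subgroup can be made commutative. Restrictions of this kind had been conjectured for sectional curvature by Fukaya and Yamaguchi \cite{FY} and by Kapovitch, Petrunin and Tuschmann \cite[Conj. 6.1.2]{KPT}.

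Bru\`e, Naber and Semola \cite{BNS} showed that the torsion cannot be made commutative: they used finite Heisenberg groups to build closed manifolds of fixed dimension and positive Ricci curvature whose fundamental groups are not uniformly virtually abelian. This leaves open which families of groups occur, and whether a two-sided bound on the Ricci curvature imposes further restrictions. For sectional curvature a two-sided bound does make a difference, since the fundamental group of an almost flat manifold is torsion-free \cite{Gromov}.

We settle both points: the conclusion of Kapovitch and Wilking is the only restriction.

\begin{thm}
\label{main}
For a family $\mathcal G$ of groups the following conditions are equivalent.
\begin{itemize}
\item[(i)] There is an integer $n$ such that every group in $\mathcal G$ is the fundamental group of a closed almost Ricci-flat $n$-manifold.
\item[(ii)] There are integers $C$ and $\ell$ such that every group in $\mathcal G$ contains a subgroup of index at most $C$ that is nilpotent of length at most $\ell$.
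\end{itemize}
\end{thm}

The implication (i)$\Rightarrow$(ii) is the theorem of Kapovitch and Wilking. We deduce the opposite implication from a statement about nilpotent groups, in which the dimension is explicit.

\begin{thm}
\label{nilp}
Let $\Lambda$ be a finitely generated torsion-free nilpotent group of Hirsch length $m$. Then every quotient of $\Lambda$ is the fundamental group of a closed almost Ricci-flat manifold of dimension $2m+5$.
\end{thm}

\begin{cor}
\label{heis}
\begin{itemize}
\item[(i)] For every $N$ there is a closed almost Ricci-flat $11$-manifold whose fundamental group is finite and has no commutative subgroup of index less than $N$.
\item[(ii)] For every $c\ge 2$ and every prime $p$ there is a closed almost Ricci-flat manifold of dimension $c(c+1)+5$ whose fundamental group is a finite $p$-group of nilpotency class $c$. In particular, the class of finite fundamental groups in this dimension cannot be reduced below $c$ by passing to subgroups of bounded index.
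\end{itemize}
\end{cor}

\begin{proof}[Proof of Corollary \ref{heis} (assuming Theorem \ref{nilp})]
Let $U_d(A)$ be the group of upper unitriangular $d\times d$ matrices over a ring $A$. The group $U_{c+1}(\Z)$ is torsion-free nilpotent of Hirsch length $c(c+1)/2$, and it maps onto $U_{c+1}(\Z/N\Z)$. For (i) take the Heisenberg group $U_3(\Z/N\Z)$, whose commutative subgroups have index at least $N$ \cite[Sect. 3]{Zarhin}. For (ii) take $U_{c+1}(\Z/p\Z)$, and note that a proper subgroup of a $p$-group has index at least $p$.
\end{proof}

Our metrics collapse, and they have no uniform lower bound on sectional curvature. So the conjectures of \cite{FY,KPT} themselves are not affected.

The geometric tool goes back to Anderson \cite{Anderson}, who used the Riemannian Schwarzschild metric to perform surgery on a short circle while keeping the Ricci curvature small. In a collapsed nilmanifold the shortest circles are central, so this surgery alone does not impose arbitrary relations. We therefore perform the surgeries first and add the circles of the nilmanifold afterwards, one at a time. Each new circle creates an obstruction to adding later ones. We remove it by a further surgery along a \emph{curved} totally geodesic submanifold.

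Here is the plan. In Section \ref{marked} we introduce marked manifolds and reduce Theorem \ref{nilp} to a statement about central extensions. Section \ref{finite} derives Theorem \ref{main} from Theorem \ref{nilp}. In Section \ref{schw} we solve a linear equation on the Schwarzschild space. In Section \ref{surgery} we use the solution to carry out the surgery, and then prove the statement about central extensions.

\section{Marked manifolds}
\label{marked}

A \emph{marked manifold} is a closed connected manifold $M$ together with finitely many disjoint open subsets identified with
$$D_0\times\R^2,\ \dots,\ D_s\times\R^2,$$
where each $D_i$ is closed, connected and \emph{simply connected}. We call these subsets \emph{tubes}, identify $D_i$ with $D_i\times\{0\}$, and put
$$M^{\circ}=M\setminus(D_0\cup\dots\cup D_s).$$
The unit circle of $\R^2$ in the $i$th tube defines a conjugacy class in $\pi_1(M^{\circ})$, the $i$th \emph{meridian}. By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\pi_1(M^{\circ})$ by the normal closure of the meridians.

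The group $\OO(2)$ acts on each tube through the factor $\R^2$. A metric on $M$ is \emph{admissible} if it is $\OO(2)$-invariant in some neighborhood of each $D_i$. The neighborhood may depend on the metric.

\begin{defn}
Let $\Pi$ be a group and $\mu_0,\dots,\mu_s\in\Pi$. The tuple $(\Pi;\mu_0,\dots,\mu_s)$ is \emph{realized in dimension $n$} if there is a marked $n$-manifold $M$ such that
\begin{itemize}
\item some isomorphism $\pi_1(M^{\circ})\cong\Pi$ takes the $i$th meridian to the conjugacy class of $\mu_i$ for all $i$;
\item $M$ carries admissible metrics $g_j$ with bounded diameters and $\|\Ric(g_j)\|\to0$.
\end{itemize}
\end{defn}

\begin{thm}
\label{central}
\begin{itemize}
\item[(i)] The tuple $(\Z;1,\dots,1)$, with any positive number of entries $1$, is realized in dimension $5$.
\item[(ii)] Suppose that $(\Pi;\mu_0,\dots,\mu_s)$ is realized in dimension $n$. Let
$$1\to\Z\to\hat\Pi\to\Pi\to1$$
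be a central extension, and let $\hat\mu_i\in\hat\Pi$ be arbitrary lifts of the $\mu_i$. Then $(\hat\Pi;\hat\mu_0,\dots,\hat\mu_s)$ is realized in dimension $n+2$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{nilp} (assuming Theorem \ref{central})]
Let $K$ be a normal subgroup of $\Lambda$. Like every subgroup of $\Lambda$, it has a finite set of generators $r_1,\dots,r_s$. Let $r_0$ be the identity of $\Lambda$. The group $\Lambda$ has a central series with $m$ infinite cyclic factors, so $\Lambda\times\Z$ is obtained from $\Z$ by $m$ successive central extensions by $\Z$. By Theorem \ref{central}, the tuple
$$\bigl(\Lambda\times\Z;\ (r_0,1),(r_1,1),\dots,(r_s,1)\bigr)$$
is realized by a marked manifold $M$ of dimension $2m+5$. The elements $(r_i,1)$ generate the normal subgroup $K\times\Z$. Hence $\pi_1(M)\cong\Lambda/K$.
\end{proof}

The proof of Theorem \ref{central} occupies Sections \ref{schw} and \ref{surgery}.

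\section{Finite extensions}
\label{finite}

Call an action of a finite group on a closed manifold $X$ \emph{good} if $X$ is connected, simply connected, and carries invariant metrics $g_j$ with bounded diameters and $\|\Ric(g_j)\|\to0$. A product of good actions is good. If a closed almost Ricci-flat manifold has finite fundamental group, then this group has a free good action on the universal cover.

\begin{rem}
\label{induce}
Let $H$ be a subgroup of a finite group $G$, and suppose that $H$ has a free good action on $X$. Put
$$Y=\{f\colon G\to X\mid f(ab)=a\cdot f(b)\ \text{for all } a\in H,\ b\in G\}\cong X^{[G:H]}.$$
The group $G$ acts on $Y$ by $(\gamma f)(b)=f(b\gamma)$. It preserves the product metrics, so the action is good. If $\gamma\in H$ fixes $f$, then $f(1)=f(\gamma)=\gamma\cdot f(1)$, and so $\gamma=1$. Thus $H$ acts freely on $Y$.

By Theorem \ref{nilp}, a finite cyclic group has a free good action in dimension $7$. Apply the construction above to each cyclic subgroup of $G$ and take the product. We find that \emph{every finite group $G$ has a free good action in dimension at most $7|G|^2$}.
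\end{rem}

\begin{rem}
\label{cryst}
Let $\Gamma$ be a finitely generated virtually nilpotent group. The quotient of $\Gamma$ by its maximal finite normal subgroup is almost crystallographic \cite[Ch. 3]{Dekimpe}. That is, it is a discrete cocompact subgroup of $L\rtimes\Phi$, where $L$ is a simply connected nilpotent Lie group and $\Phi$ is a finite group of automorphisms of $L$. So $\Gamma$ acts properly and cocompactly on $L$, and $\dim L$ is the Hirsch length of $\Gamma$.

Fix a $\Phi$-invariant inner product on the Lie algebra of $L$. Let $V_i$ be the orthogonal complement of the $(i+1)$st term of the lower central series in the $i$th term. For $0<t\le1$, multiply lengths in $V_i$ by $t^{3^i}$. The corresponding left-invariant metrics on $L$ are $\Gamma$-invariant, and the diameter of $L/\Gamma$ stays bounded. Since $[V_i,V_j]$ lies in the sum of the $V_k$ with $k>\max(i,j)$, the structure constants in an orthonormal basis tend to $0$ as $t\to0$. Hence so does the curvature.
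\end{rem}

The argument below follows Wilking \cite{Wilking} in making the action on $L$ free by means of a compact factor.

\begin{proof}[Proof of Theorem \ref{main} (assuming Theorem \ref{nilp})]
Assume (ii) and let $\Gamma\in\mathcal G$. Intersecting conjugates, we get a normal subgroup $N\subset\Gamma$ of index at most $C!$ that is nilpotent of length at most $\ell$. Choose a torsion-free subgroup $\Gamma_0\subset N$ that is normal and of finite index in $\Gamma$.

The finite group $N/\Gamma_0$ is a quotient of the free nilpotent group of rank $\ell$ and class $\ell$. The latter is torsion-free, and its Hirsch length $m$ depends only on $\ell$. By Theorem \ref{nilp} and Remark \ref{induce}, there are
\begin{itemize}
\item a good action of $\Gamma/\Gamma_0$ on a manifold $Y$ of dimension at most $(2m+5)C!$, whose restriction to $N/\Gamma_0$ is free;
\item a free good action of $\Gamma/N$ on a manifold $Y'$ of dimension at most $7(C!)^2$.
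\end{itemize}
Let $L$ be as in Remark \ref{cryst}, so that $\dim L\le\ell$. The diagonal action of $\Gamma$ on the simply connected manifold $L\times Y\times Y'$ is proper and cocompact. An element with a fixed point has finite order, lies in $N$ because of the factor $Y'$, and then lies in $\Gamma_0$ because of the factor $Y$. So it is trivial, and
$$M=(L\times Y\times Y')/\Gamma$$
is a closed manifold with fundamental group $\Gamma$. For a product metric, the diameter of $M$ is at most the sum of the diameters of $L/\Gamma$, $Y$ and $Y'$. Hence $M$ is almost Ricci-flat. Its dimension is at most
$$n_0=\ell+(2m+5)C!+7(C!)^2.$$

It remains to make all the dimensions equal. There are closed simply connected almost Ricci-flat manifolds of dimension $4$ (a K3 surface \cite{Yau}) and of dimension $5$ (Theorem \ref{nilp} with $m=0$). Their products exist in every dimension $\ge12$. Multiplying $M$ by such a product, we obtain (i) with $n=n_0+12$.
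\end{proof}

\section{Schwarzschild metrics}
\label{schw}

We write $\Delta=\tr\Hess$, and $\mathcal L_g$ for the linearization of the Ricci tensor at a metric $g$:
\begin{equation}
\label{lin}
2(\mathcal L_gT)_{ab}=\nabla^c\nabla_aT_{bc}+\nabla^c\nabla_bT_{ac}-\nabla^c\nabla_cT_{ab}-\nabla_a\nabla_b\tr T.
\end{equation}
If $|T|\le1/2$, then
\begin{equation}
\label{quad}
|\Ric(g+T)-\Ric(g)-\mathcal L_gT|\le C\bigl(|T|\,|\nabla^2T|+|\nabla T|^2\bigr),
\end{equation}
where $C$ depends only on the dimension. Indeed, the difference $A$ of the two Levi-Civita connections is a sum of contractions of $(g+T)^{-1}\otimes\nabla T$, and the difference of the Ricci tensors is a sum of contractions of $\nabla A$ and $A\otimes A$. Note that the curvature of $g$ does not enter \eqref{quad}.

Fix $q\ge3$ and put $Z=S^{q-1}\times\R^2$. Let $d\omega^2$ be the unit round metric on $S^{q-1}$, let $(t,\tau)$ be polar coordinates on $\R^2$, and put $r=1+t^2$. For $\lambda$ near $0$ define
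$$F_\lambda(r)=1-\lambda r^2-(1-\lambda)r^{2-q},\qquad c_\lambda=\frac{2}{F_\lambda'(1)}=\frac{2}{q-2-q\lambda},$$
$$h_\lambda=\frac{dr^2}{F_\lambda}+c_\lambda^2F_\lambda\,d\tau^2+r^2d\omega^2.$$
These are the Riemannian Schwarzschild metrics with a cosmological constant. Write $F_\lambda=(r-1)f$. Then $f(1)=2/c_\lambda$, and the first two terms of $h_\lambda$ add up to
$$\frac4f\,(dt^2+t^2d\tau^2)+\frac{4}{r-1}\Bigl(\frac{f}{f(1)^2}-\frac1f\Bigr)(t^2d\tau)^2 .$$
This expression is smooth at the origin of $\R^2$. Hence, on every compact subset of $Z$, the $h_\lambda$ with small $\lambda$ form a smooth family of metrics. The eigenvalues of $\Ric(h_\lambda)$ are
$$-\frac{F_\lambda''}{2}-\frac{(q-1)F_\lambda'}{2r}\qquad\text{and}\qquad-\frac{F_\lambda'}{r}+\frac{(q-2)(1-F_\lambda)}{r^2},$$
and both are equal to $q\lambda$. Put
$$h=h_0,\qquad F=F_0=1-r^{2-q},\qquad c=c_0,\qquad \dot h=\partial_\lambda h_\lambda|_{\lambda=0}.$$
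Then $h$ is a Ricci-flat metric on all of $Z$, and
\begin{equation}
\label{hdot}
\mathcal L_h\dot h=qh.
\end{equation}

\begin{lem}
\label{correction}
There are a smooth function $u$ and a smooth symmetric $2$-tensor $k$ on $(Z,h)$, both invariant under $\OO(q)\times\OO(2)$, such that
$$\Delta u=1,\qquad\mathcal L_hk=\Hess u,$$
and $|\nabla^ju|+|\nabla^jk|\le Cr^{2-j}$ for $j=0,1,2$.
\end{lem}

\begin{proof}
For a function of $r$ we have $\Delta u=r^{1-q}(r^{q-1}Fu')'$. So $\Delta u=1$ if
$$u'(r)=\frac{r^q-1}{q\,r\,(r^{q-2}-1)},\qquad u(1)=0.$$
This rational function has no pole on $[1,\infty)$, hence $u$ is smooth on $Z$. Since $\dim Z=q+1$, formula \eqref{lin} gives
$$\mathcal L_h(uh)=-\frac{q-1}{2}\Hess u-\frac12h.$$
In view of \eqref{hdot}, we may take
$$k=-\frac{2}{q-1}\Bigl(uh+\frac{1}{2q}\dot h\Bigr).$$

It suffices to check the bounds for $r\ge2$, where we use the coordinates $(y,\tau)$ with $y=r\omega\in\R^q$. All coefficients of $h$, $u$ and $\dot h$ are independent of $\tau$. Those of $h-|dy|^2-c^2d\tau^2$ have $j$th derivatives $O(r^{2-q-j})$. Those of $u$ and $\dot h$ have $j$th derivatives $O(r^{2-j})$, because $u'$ and $\partial_\lambda F_\lambda=r^{2-q}-r^2$ are rational functions that grow like $r$ and $r^2$ respectively. The bounds follow.
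\end{proof}

\section{Surgery and central extensions}
\label{surgery}

Let $B$ be a closed connected manifold with an open subset identified with $\Sigma\times\R^q$. Here $q\ge3$, and $\Sigma=\Sigma\times\{0\}$ is a closed manifold, possibly disconnected. We write $x$ for the coordinate on $\R^q$. Define the closed manifold
$$B_\Sigma=\bigl((B\setminus\Sigma)\times S^1\bigr)\cup\bigl(\Sigma\times S^{q-1}\times\R^2\bigr)$$
by identifying $(\sigma,t\omega,\tau)$ with $(\sigma,\omega,te^{i\tau})$ for $t>0$. It is the result of surgery on $B\times S^1$ along the circles $\{\sigma\}\times S^1$, $\sigma\in\Sigma$, and it has a natural projection to $B$. The submanifold $\Sigma\times S^{q-1}\times\{0\}$, of codimension $2$, is called the \emph{horizon}.

The next statement is Anderson's surgery \cite{Anderson} when $\Sigma$ is finite. If $\Sigma$ is curved, then simply inserting the Schwarzschild metric produces a Ricci tensor of the size of the curvature of $\Sigma$. Lemma \ref{correction} serves to cancel it.

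\begin{prop}
\label{glue}
Let $g$ be a metric on $B$ such that, near $\Sigma$,
\begin{equation}
\label{jet}
g=g_\Sigma+|dx|^2+O(|x|^2)
\end{equation}
for some metric $g_\Sigma$ on $\Sigma$. Let $\varepsilon,\rho_0>0$ and $U=\Sigma\times\{|x|<\rho_0\}$. Then $B_\Sigma$ has a metric $g'$ with the following properties.
\begin{itemize}
\item[(a)] $\|\Ric(g')\|\le\|\Ric(g)\|+\varepsilon$ and $\diam(g')\le2\diam(g)+1$.
\item[(b)] Over $B\setminus U$, the metric $g'$ is the product of $g$ and a constant multiple of $d\tau^2$. It is invariant everywhere under the maps $\tau\mapsto\pm\tau+\mathrm{const}$.
\item[(c)] If $g$ is invariant on $U$ under a subgroup of $\OO(q)$ acting on $x$, then $g'$ is invariant over $U$ under the same subgroup.
\end{itemize}
\end{prop}

\begin{proof}
Let $R<\rho_0$ be a small positive number, and put $\delta=R^6$. All constants in this proof may depend on $g$, but not on $R$. Consider the function $\rho=\delta r$ on $Z$. By a change of the radial coordinate we identify the part of $B_\Sigma$ over $\{|x|\le R\}$ with the subset $\{\rho\le R\}$ of $\Sigma\times Z$, in such a way that $x=\rho\omega$ for $\rho\ge2\delta$. This identification commutes with $\OO(q)\times\OO(2)$. Let us call a tensor $T$ \emph{small} with respect to a given metric if
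$$|\nabla^jT|\le C\rho^{2-j},\qquad j=0,1,2.$$
For a small tensor the right-hand side of \eqref{quad} is $O(\rho^2)$.

\emph{Step 1: the metric near the horizon.} Let $S$ be the scalar curvature of $g_\Sigma$. On $\{\rho\le R\}$ put
$$G_0=g_\Sigma+\delta^2h,\qquad T=2\delta^2u\,\Ric(g_\Sigma)+\delta^4S\,k,\qquad G=G_0+T.$$
By Lemma \ref{correction}, $T$ is small with respect to the product metric $G_0$. In particular, $G$ is a metric when $R$ is small. The same lemma shows that a second covariant derivative of $T$ is $O(\rho)$ if at least one of the two differentiations is along $\Sigma$.

So, up to $O(\rho)$, we may compute $\mathcal L_{G_0}T$ from \eqref{lin} by keeping only the derivatives along $Z$. The mixed block of the result vanishes, since $T$ is block diagonal. The $\Sigma$-block is
$$-(\Delta u)\Ric(g_\Sigma)=-\Ric(g_\Sigma).$$
The $Z$-block has one contribution from $k$ and one from the trace of the first term of $T$. It equals
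$$\delta^2S\,\mathcal L_hk-\delta^2S\,\Hess u=0.$$
Since $\Ric(G_0)=\Ric(g_\Sigma)$, we obtain from \eqref{quad} that
\begin{equation}
\label{inner}
|\Ric(G)|\le C\rho\le CR.
\end{equation}

\emph{Step 2: interpolation.} On the region $R^2\le\rho\le R$ consider the metrics
$$G_1=g_\Sigma+|dx|^2+\delta^2c^2d\tau^2,\qquad\bar g=g+\delta^2c^2d\tau^2.$$
We have
$$\delta^2h=F^{-1}d\rho^2+\rho^2d\omega^2+\delta^2c^2F\,d\tau^2,\qquad1-F=(\delta/\rho)^{q-2}.$$
As $\delta\le\rho^3$ in this region, $G_0-G_1$ is small with respect to $G_1$. Hence $T_1=G-G_1$ is small with respect to $G_1$. So is $T_2=\bar g-G_1$, by \eqref{jet}.

We use a logarithmic cutoff, the usual device for joining metrics with a common $1$-jet (compare \cite{Gao,BH}). Fix a smooth function $\psi\colon[1,2]\to[0,1]$ that equals $0$ near $1$ and equals $1$ near $2$. Put $\chi=\psi(\log\rho/\log R)$, so that
$$|\nabla^j\chi|\le\frac{C\rho^{-j}}{|\log R|},\qquad j=1,2.$$
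Define $g'$ to be $G$ for $\rho\le R^2$, to be $\chi G+(1-\chi)\bar g$ for $R^2\le\rho\le R$, and to be $\bar g$ on the rest of $B_\Sigma$. Properties (b) and (c) hold by construction.

In the middle region, $g'-G_1=\chi T_1+(1-\chi)T_2$ is small, and
$$\mathcal L_{G_1}\bigl(\chi T_1+(1-\chi)T_2\bigr)=\chi\mathcal L_{G_1}T_1+(1-\chi)\mathcal L_{G_1}T_2+O(1/|\log R|).$$
Applying \eqref{quad} to each of the three small tensors, we get
$$\Ric(g')=\chi\Ric(G)+(1-\chi)\Ric(\bar g)+O(1/|\log R|).$$
The metrics involved differ from one another by $O(R^2)$. Together with \eqref{inner}, this gives
$$\|\Ric(g')\|\le\|\Ric(g)\|+C/|\log R|.$$

\emph{Step 3: the diameter.} Every point with $\rho\le R$ is joined to the hypersurface $\rho=R$ by a radial path of length at most
$$2\delta\int_1^{R/\delta}F^{-1/2}dr\le CR.$$
The rest of $B_\Sigma$ is the Riemannian product of $B\setminus\{|x|<R\}$ and a circle of length $2\pi c\delta$. Take a path in $B$ with endpoints outside $\{|x|<R\}$. Each of its arcs inside $\{|x|<R\}$ may be replaced by an arc in $\{|x|=R\}$ with the same endpoints. For the metric $g_\Sigma+|dx|^2$ this can be done with a loss of at most the factor $\pi/2$ in length. So for $g$ the factor is less than $2$ when $R$ is small. Hence $\diam(g')\le2\diam(g)+CR$, and (a) holds for small $R$.
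\end{proof}

\begin{rem}
\label{bundle}
Let $P\to M$ be a principal circle bundle over a closed manifold with metric $g$, and let $\theta$ be a connection form. For the metrics $g_b=g+b^2\theta^2$ on $P$ we have, as $b\to0$,
$$\|\Ric(g_b)\|\le\|\Ric(g)\|+O(b),\qquad\diam(g_b)\le\diam(g)+\pi b.$$
The first estimate follows from the standard formulas for the Ricci tensor of such a metric; see \cite[Sect. 2.1]{Lott}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{central}]
(i) Let $B$ be a K3 surface with a Ricci-flat metric \cite{Yau}, and let $\Sigma$ consist of $s+1$ points. Choose disjoint charts $\R^4$ around them that agree with normal coordinates near the origin, so that \eqref{jet} holds. Put $M=B_\Sigma$, and take the $s+1$ components of $\Sigma\times S^3\times\R^2$ as tubes. The metrics of Proposition \ref{glue} are admissible by (b). By (a) they have bounded diameters and arbitrarily small Ricci curvature. Finally, $M^{\circ}=(B\setminus\Sigma)\times S^1$ has fundamental group $\Z$, and every meridian is the generator.

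(ii) Let $M$ realize $(\Pi;\mu_0,\dots,\mu_s)$. We first construct a marked manifold $M'$ without reference to any metric, and then construct metrics on it.

The given central extension corresponds to a principal circle bundle over $K(\Pi,1)$ whose total space is a $K(\hat\Pi,1)$. Let $P^{\circ}\to M^{\circ}$ be its pullback under the classifying map. Then $\pi_1(P^{\circ})\cong\hat\Pi$. Since $D_i$ is simply connected, the restriction of the classifying map to $D_i\times(\R^2\setminus\{0\})$ factors through a circle up to homotopy. So the bundle is trivial over this set. A trivialization determines a lift of $\mu_i$ to $\hat\Pi$. Multiplying the trivialization by powers of the angle map $\R^2\setminus\{0\}\to S^1$, we obtain all the lifts. Choose the trivialization that gives $\hat\mu_i$, and use it to extend the bundle over $D_i$. We get a principal circle bundle $P\to M$ that contains the open sets $D_i\times\R^2\times S^1$.

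The submanifolds $D_i\times S^1$ of $P$ have the required meridians, but they are not simply connected. To correct this, identify an open arc around $0\in S^1$ with $\R$, and put
$$\Sigma=\bigcup_iD_i\times\{0\}\times\{0\},\qquad\Sigma\times\R^3=\bigcup_iD_i\times\R^2\times\R\subset P,\qquad M'=P_\Sigma.$$
Then $\dim M'=n+2$. The part of $M'$ over the $i$th tube of $M$ is $D_i\times W$, where
$$W=\bigl(((\R^2\times S^1)\setminus\{(0,0)\})\times S^1\bigr)\cup(S^2\times\R^2).$$
The action of $\OO(2)$ on the tube induces an action on $W$. On the piece $S^2\times\R^2$ it is the action on $S^2\subset\R^2\times\R$ that fixes the two poles. The fixed set in $W$ consists of the cylinder $\{0\}\times(S^1\setminus\{0\})\times S^1$ and the two planes $\{\text{pole}\}\times\R^2$, which close up its ends. So it is a $2$-sphere. Its equivariant normal bundle is the tensor product of the standard representation $\R^2$ with a real line bundle, and a real line bundle over $S^2$ is trivial. Therefore
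$$D_i'=D_i\times S^2$$
has an equivariant tubular neighborhood $D_i'\times\R^2$. The $D_i'$ are simply connected, so these neighborhoods make $M'$ a marked manifold.

The horizon meets $(M')^{\circ}$ in a nonempty submanifold of codimension $2$, whose complement is $P^{\circ}\times S^1$. Putting this submanifold back kills exactly the class of the factor $S^1$. Hence
$$\pi_1((M')^{\circ})\cong\pi_1(P^{\circ})\cong\hat\Pi.$$
The meridian of $D_i'$ may be computed at a point of the cylinder, and so it is the class of $\hat\mu_i$.

Now let $g$ be an admissible metric on $M$, and let $\varepsilon>0$. Choose a connection on $P$ that is the product connection near each $D_i$. Let $g_b$ be as in Remark \ref{bundle}, with $b$ so small that
$$\|\Ric(g_b)\|\le\|\Ric(g)\|+\varepsilon,\qquad\diam(g_b)\le\diam(g)+1.$$
Near $D_i\times S^1$ the metric $g_b$ is the product of $g$ and a circle, and it is $\OO(2)$-invariant.

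The submanifold $D_i$ is the fixed set of a local isometric action, so it is totally geodesic in $M$. The two coordinate lines in its normal bundle are the eigenlines of a reflection in $\OO(2)$, so they are orthogonal and parallel. It follows that $\Sigma$ is totally geodesic in $(P,g_b)$, and that the unit vectors along the three coordinate axes of $\R^3$ form a parallel orthonormal normal frame. In the Fermi coordinates defined by this frame, $g_b$ has the form \eqref{jet}.

The Fermi coordinates are $\OO(2)$-equivariant. Along $\Sigma$, their differential differs from that of our fixed coordinates on $\Sigma\times\R^3$ by positive diagonal matrices that commute with $\OO(2)$. By the uniqueness of equivariant tubular neighborhoods \cite[Ch. VI]{Bredon}, the two coordinate systems are related near $\Sigma$ by a diffeomorphism of $P$ that is supported in $\bigcup_iD_i\times\R^2\times S^1$ and is equivariant there. After pulling $g_b$ back by this diffeomorphism, we may assume that \eqref{jet} holds in the fixed coordinates. The metric is still $\OO(2)$-invariant in a neighborhood $V$ of $\bigcup_iD_i\times S^1$.

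Apply Proposition \ref{glue} with $q=3$ and $U\subset V$. By (b) and (c), the resulting metric $g'$ on $M'$ is $\OO(2)$-invariant over $V$, and hence admissible. By (a),
$$\|\Ric(g')\|\le\|\Ric(g)\|+2\varepsilon,\qquad\diam(g')\le2\diam(g)+3.$$
Let $g$ run through the metrics $g_j$ on $M$, and let $\varepsilon\to0$. We conclude that $M'$ realizes $(\hat\Pi;\hat\mu_0,\dots,\hat\mu_s)$.
\end{proof}

\end{document}
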